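\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Exa}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\partial\Omega}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\WF}{\operatorname{WF}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\begin{document}
\title[Hypoellipticity in the absence of propagation]{Hypoellipticity of the $\bar\partial$-Neumann problem and of the Kohn Laplacian in the absence of propagation}
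\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any smooth bounded pseudoconvex domain of $\C^n$ the $\db$-Neumann problem and the Kohn Laplacian are hypoelliptic unless holomorphic extendibility propagates along the boundary at an almost linear rate. Hypoellipticity of the $\db$-Neumann problem is shown to be equivalent to a fixed gain off the diagonal. This gain holds uniformly over all pseudoconvex subdomains if and only if there is no such propagation.
\end{abstract}
\maketitle

\section{Introduction}
N.~Hanges and F.~Treves showed in \cite{HT83} that a complex curve in a real hypersurface carries holomorphic extendibility from any of its points to all the others. Such a curve is also the classical obstruction to local regularity in the $\db$-Neumann problem (Kohn \cite{K77}). L.~Baracco, T.V.~Khanh and G.~Zampieri found in \cite{BKZ09} that the two phenomena also occur together in a boundary without complex curves, namely
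\begin{equation}\label{model}
x_2=e^{-1/|y_1|^s}.
\end{equation}
Here real lines are propagators for $s\ge1$, which is the range where $\Box_b$ is not hypoelliptic (Christ \cite{Ch02}). With $z_1$ in place of $y_1$ there is hypoellipticity for all $s$ (Kohn \cite{K00}), and they attributed this to the lack of propagators. This raises the question of whether lack of propagation always gives hypoellipticity.

The known criteria rest on a gain of regularity. It can be subelliptic (Kohn--Nirenberg \cite{KN65}, Catlin \cite{C87}) or superlogarithmic (Christ \cite{Ch01}, Kohn \cite{K02}). It can also be asked for only after multiplication by the derivatives of a system of cut-off functions. This approach, which starts from \cite{K00}, was developed in \cite{BKZ14,BPZ13,BPZ14,F14}. A necessary and sufficient condition is known for tubes in $\C^2$ \cite{Ch02}. In general, the position of the degenerate set does not decide the matter: hypoellipticity may fail when this set is a curve transversal to the complex tangent space (Christ \cite{Ch01b}).

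We answer the question affirmatively for every smooth bounded pseudoconvex domain $\Om\subset\C^n$. Take the holomorphic functions in $\Om$ which extend to the $t$-neighborhood of a compact set $K\subset\bO$, and let $R(p;K,t)$ be the radius of the largest ball about $p\in\bO$ to which they all extend. When nothing propagates, $R=0$ away from $K$ for small $t$. We only assume that
\begin{equation}\label{intro}
R(p;K,t)=O(t^\gamma)\quad\text{away from $K$, for some fixed $\gamma>1$.}
\end{equation}
We prove that the $\db$-Neumann problem is then hypoelliptic in all positive degrees, with no loss of derivatives (Theorem~\ref{tN}). The Kohn Laplacian $\Box_b$ is also hypoelliptic, with the usual proviso in the extreme degrees (Theorem~\ref{tb}). Both statements are local, and no lower bound on the Levi form is involved. They apply, for instance, to every convex boundary which contains no complex tangential segment, however flat it is.

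The main point is that a small gain \emph{off the diagonal} improves itself. Let $\delta$ be the distance to $\bO$, and let $T$ be the Bergman projection, the canonical solution operator of $\db$, or its adjoint. We show in Theorem~\ref{tcrit} that the $\db$-Neumann problem is hypoelliptic if and only if, for some $\eta>0$ and all disjoint compact sets $K$, $L$,
\begin{equation}\label{intro2}
\int_L|Tf|^2\delta^{-\eta}\le C_{K,L}\|f\|^2,\qquad \supp f\subset K.
\end{equation}
We end with a converse (Theorem~\ref{tequiv}): \eqref{intro} holds if and only if \eqref{intro2} holds for the operators of all pseudoconvex subdomains of $\Om$ with the same constants. In that case \eqref{intro} holds for every $\gamma$. The converse makes essential use of subdomains. We do not claim that propagation always destroys hypoellipticity on $\Om$ itself.

\section{Turning lack of propagation into barriers}
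Throughout, $\Om\Subset\C^n$, $n\ge2$, is a pseudoconvex domain with $C^\infty$ boundary. We write ``psh'' for plurisubharmonic, denote by $\nu_p$ the outer unit normal at $p\in\bO$, and set
\[
\delta(z)=\dist(z,\bO),\quad \Lambda_\eps=\{z\in\C^n:\delta(z)<\eps\},\quad \LL\phi(X)=\sum\phi_{z_j\bar z_k}X_j\bar X_k.
\]
We fix $\rho_0>0$ so small that, for all $p\in\bO$, the sets $\Om\cap B(p,\rho)$, $\rho\le\rho_0$, are connected, and the derivative of the signed distance along $\nu_p$ is at least $\frac12$ on $B(p,10\rho_0)$. Radii $\rho$ are always smaller than $\rho_0$. By \cite{DF77} there are a smooth defining function $r$ and $a\in(0,1)$ such that
\begin{equation}\label{DF}
\lambda:=-(-r)^a\quad\text{satisfies}\quad \LL\lambda(X)\ge c|\lambda||X|^2\ \text{ in }\Om.
\end{equation}
(If $\lambda_0$ is a psh function of this form, take $-\lambda=(-\lambda_0)^{1/2}(M^2-|z|^2)^{1/2}$ with $M$ large.)

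For a compact set $K\subset\bO$ put $\Om_{K,t}=\Om\cup\{z:\dist(z,K)<t\}$. For $p\in\bO$, let $R(p;K,t)$ be the supremum of the $R\in[0,\rho_0]$ such that, for every $f$ holomorphic in $\Om_{K,t}$, the restriction of $f$ to $\Om\cap B(p,R)$ extends holomorphically to $B(p,R)$.

\begin{Def}
Let $W\subset\bO$ be open.

(i) Extendibility is \emph{damped} on $W$ if there is $\gamma>1$ such that
\[
\sup_{p\in L}R(p;K,t)=O(t^\gamma)\quad\text{as }t\to0
\]
for all disjoint compact sets $L\subset W$ and $K\subset\bO$.

(ii) $W$ \emph{has barriers} if there is $\eta>0$ such that, for all $p\in W$ and all small $\rho$, some psh function $u:\Om\to[-1,0)$ satisfies
\[
u=-1\ \text{ outside }B(p,\rho),\qquad -u\le C\delta^\eta\ \text{ near }p.
\]
The constant $C$ and the neighborhood of $p$ may depend on $p$ and $\rho$.
\end{Def}

Suppose that for all $K$, $L$ as in (i) some holomorphic function in $\Om$ extends across $K$ but across no point of $L$. Then the supremum in (i) vanishes for small $t$. Thus lack of propagation implies damping.

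To obtain (ii) it suffices to find, for each $z_o\in\Om$ near $p$, a psh function $v:\Om\to[-1,0]$ which equals $-1$ outside $B(p,\rho/2)$ and satisfies $-v(z_o)\le C\delta(z_o)^\eta$, with $C$ independent of $z_o$. In fact, the regularized supremum of these functions is a barrier, being negative by the maximum principle. We use this remark without further mention.

\begin{Pro}\label{pbar}
If extendibility is damped on $W$, then $W$ has barriers.
\end{Pro}
\begin{proof}
Fix $p\in W$ and a small $\rho$. Let $K=\bO\setminus B(p,\rho)$, $L=\bO\cap\bar B(p,\rho/2)$ and $t\le\rho$. For $z\in\Om$, let $d(z)$ be the radius of the largest ball about $z$ to which the germs at $z$ of all holomorphic functions in $\Om_{K,t}$ extend. This is the boundary distance in the envelope of holomorphy of $\Om_{K,t}$. Hence $d$ is locally $1$-Lipschitz and, by Oka's theorem, $-\log d$ is psh. Clearly $d\ge\delta$. If $q$ is a point of $\bO$ nearest to $z$, then
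\begin{equation}\label{dR}
d(z)\le\delta(z)+R(q;K,t)\quad\text{provided that } R(q;K,t)<\rho_0.
\end{equation}
Indeed, if $R\le\rho_0$ and $B(q,R)\subset B(z,d(z))$, the extension of $f$ agrees with $f$ on $B(z,\delta(z))$, and therefore on the connected set $\Om\cap B(q,R)$.

We now patch translates of $-\log d$, as is done in the construction of bounded exhaustion functions (cf.\ \cite{H08}). On $\Om\cap B(p,3\rho)$ define, for $j\ge0$,
\begin{gather*}
s_j=32^{-j}\,\frac t{128},\qquad d_j(z)=d(z-s_j\nu_p),\\
v_j=-2^{-j}\log\frac{4d_j}{s_j},\qquad U_j=\{d_j<32s_j\}.
\end{gather*}
The $v_j$ are psh, and they are negative because $d_j\ge s_j/2$. The family $\{U_j\}$ is locally finite. For $j\ge1$ we have $d_{j-1}\le2s_{j-1}$ on $\bar U_j$. Thus $\bar U_j\subset U_{j-1}$, and
\[
v_{j-1}\ge-2^{-j}\log64>-2^{-j}\log128=v_j\quad\text{on }\partial U_j.
\]
Also $v_0=-\log128$ on $\partial U_0$. It follows that
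\[
v(z)=\max\big(\{-\log64\}\cup\{v_j(z):z\in U_j\}\big)
\]
is psh and negative.

Let $|z-p|\ge2\rho$. Then either $\delta(z-s_0\nu_p)\ge t/2$ or $z-s_0\nu_p$ is within $t/2$ of $K$. In both cases $d_0(z)\ge t/2$, so $z\notin U_0$. Hence $v$ extends to $\Om$ by the constant $-\log64$.

Given $z_o\in\Om$ near $p$, choose $t=\delta(z_o)^{1/\gamma}$. By \eqref{dR} and the hypothesis, $d(z_o)\le C\delta(z_o)$. Let $j$ be the largest index with $d(z_o)<31s_j$. Then $z_o\in U_j$ and
\[
-v(z_o)\le2^{-j}\log128\le C\big(d(z_o)/t\big)^{1/5}\le C\delta(z_o)^{(1-1/\gamma)/5}.
\]
It remains to divide $v$ by $\log64$.
\end{proof}

Barriers are often easy to write down. The hypotheses of the next two examples are needed only near the point under consideration.

\begin{Exa}\label{econvex}
Suppose that there are negative psh functions $h_q$, $q\in W$, with $-h_q(z)\le C|z-q|^\eta$, and with $-h_q\ge c_\rho>0$ outside $B(q,\rho)$ for each $\rho$, locally uniformly in $q$. Nothing is asked about the size of $c_\rho$. Then the functions $\max(-1,h_q/c_\rho)$ show that $W$ has barriers.

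If $\Om$ is convex and $W$ contains no complex tangential segment, we can take $h_q(z)=-\Re\sqrt{\langle q-z,\nu_q\rangle}$, since this vanishes on $\bar\Om$ only at $q$. This covers all boundaries $x_n=h(z')$ where the graph of $h$ is convex and contains no segment. Among them are the models $h=e^{-1/|z'|^s}$ of \cite{K00} and $h=\sum_je^{-1/|z_j|^s}$ of \cite{BPZ13}.
\end{Exa}

\begin{Exa}
Suppose that there are smooth functions $0\le b_\eps\le1$ on $\Om\cap\Lambda_\eps$ with $\LL b_\eps(X)\ge M_\eps^2|X|^2$ and $M_\eps/|\log\eps|\to\infty$. This is the case at points of finite type \cite{C87}, and it is the usual source of superlogarithmic estimates \cite{KZ10}. Let $\chi$ be smooth, equal to $0$ near $p$ and to $1$ outside $B(p,\rho)$, and put $g=\eps^{1-\chi}(4-e^{b_\eps})$. For $|X|=1$,
\[
\eps^{\chi-1}\LL g(X)\le-M_\eps^2-|\partial b_\eps(X)|^2+C|\log\eps||\partial b_\eps(X)|+C|\log\eps|^2,
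\]
which is negative for small $\eps$. Thus $\max(-1,C\eps^{-a}\lambda-g)$, for $C$ large, extends by $-1$ to a psh function on $\Om$. It is $O(\eps^a)$ at the points near $p$ where $\delta=\eps^2$. So there are barriers.
\end{Exa}

\section{Stacking barriers and bumping the boundary}
In this section we assume that $W$ has barriers. We first show that, in a thin layer around $\bO$, their exponent can be raised at will.

\begin{Lem}\label{lstack}
Let $L\subset W$ be compact, $U\supset L$ open in $\C^n$, and $m\ge1$. There are a neighborhood $V\subset U$ of $L$ and, for all small $\eps$, smooth functions $g$ on $\Lambda_\eps$ with $-g$ psh, such that
\[
\eps^m\le g\le2,\quad g\ge1\text{ outside }U,\quad g\le2\eps^m\text{ on }V,\quad|\nabla^kg|\le C_k\eps^{-k}g.
\]
\end{Lem}
\begin{proof}
Let $u$ be a barrier at $p\in L$, with $B(p,3\rho)\Subset U$. The function $-u(z-8\eps\nu_p)$ is defined on $\Lambda_{3\eps}\cap B(p,3\rho)$ and extends by $1$ to $\Lambda_{3\eps}$. The minimum of finitely many such functions is a plurisuperharmonic function $0<h_1\le1$ on $\Lambda_{3\eps}$. It equals $1$ outside a fixed compact subset of $U_0:=U$, and it is at most $\eps^{\eta/2}$ on a fixed neighborhood $U_1\subset U_0$ of $L$. Repeating this with $U_{l-1}$ in place of $U_0$, we get $h_l$ and $U_l$.

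Put $g_1=h_1$, and let
\[
g_l=g_{l-1}\ \text{ outside }U_{l-1},\qquad g_l=\min(g_{l-1},\eps^{(l-1)\eta/2}h_l)\ \text{ in }U_{l-1}.
\]
By induction, $g_l\le\eps^{l\eta/2}$ on $U_l$, and the minimum equals $g_{l-1}$ near $\partial U_{l-1}$. Hence $g_l$ is plurisuperharmonic. Take $l\ge2m/\eta$ and $g=g_l*\theta_\eps+\eps^m$, where $\theta_\eps$ is the standard mollifier of radius $\eps$.

Finally, $|\nabla^kg(z)|$ is at most $C_k\eps^{-k}$ times the mean of $g_l$ over $B(z,\eps)$, for $k\ge1$. By superharmonicity this mean does not exceed the mean over $B(z,\eps/2)$, which is at most $Cg(z)$.
\end{proof}

\begin{Lem}\label{lP}
Every compact set $E\subset W$ has Catlin's property $(P)$: for any $M$ there is a smooth function $0\le b\le1$ near $E$ with $\LL b(X)\ge M|X|^2$.
\end{Lem}
\begin{proof}
Apply Lemma~\ref{lstack} with $L=\{q\}$, $U=B(q,\rho/2)$ and $m=1$, to get $V_q$ and $g_q$. Cover $E$ by finitely many $V_q$ and fix a small $\eps<1/16$. Near $E$ set
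\[
b_0(z)=\max\{\rho^{-2}|z-q|^2-2g_q(z):\ |z-q|<\rho\},
\]
where $q$ runs over the chosen centers. One of the terms is at least $-1/4$, whereas those with $|z-q|\ge\rho/2$ are at most $-1$. Thus $|b_0|\le1$ and $b_0-\rho^{-2}|z|^2$ is psh. We take $\rho$ small, mollify and normalize.
\end{proof}

\begin{Pro}\label{pweight}
Let $L\subset E\subset W$ be compact, $U\supset L$ open, and $A,m\ge1$. There are neighborhoods $V$ of $L$ and $O$ of $E$ and, for all small $\eps$, smooth functions $\phi$ on $O\cap\Lambda_\eps$, such that
\begin{itemize}
\item[(i)] $\LL\phi(X)\ge A(|X|^2+|\partial\phi(X)|^2)$,
\item[(ii)] $\phi\ge0$, and $|\nabla^k\phi|\le C_k\eps^{-k}$ for $k\ge1$, with $C_k$ independent of $\eps$,
\item[(iii)] $\phi\le1$ outside $U$, and $e^{-\phi}\le\eps^m$ on $V$.
\end{itemize}
\end{Pro}
\begin{proof}
Take $g$ from Lemma~\ref{lstack} with exponent $6Am$, and $b$ from Lemma~\ref{lP} with $M=6A^2$. For $\phi_0=-\log(g/2)+e^b$ we have
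\[
\LL\phi_0(X)\ge M|X|^2+|\partial\log g(X)|^2+e^b|\partial b(X)|^2\ge M|X|^2+\tfrac16|\partial\phi_0(X)|^2.
\]
Then $\phi=\phi_0/(6A)$ has all the required properties.
\end{proof}

These weights give pseudoconvex bumps which are much higher over $K$ than over $L$.

\begin{Pro}\label{pbump}
If $\bO$ has barriers, then $\sup_{p\in L}R(p;K,t)=O(t^m)$ for all $m$ and all disjoint compact sets $K,L\subset\bO$.
\end{Pro}
\begin{proof}
Take $\phi$ as above, with $E=\bO$, $\bar U\cap K=\emptyset$ and $m\ge2$. Let $\sigma$ be the signed distance to $\bO$, negative in $\Om$, and set
\[
h=\eps^2e^{-\phi},\qquad\tilde\Om=\Om\cup\{z\in\Lambda_\eps:\sigma<h\}.
\]
Since $|\nabla h|\le C\eps$, this is a smooth domain. Pseudoconvexity of $\bO$ gives
\[
\LL\sigma(X)\ge-C|\sigma||X|^2-C|X||\partial\sigma(X)|.
\]
A complex tangent vector $X$ to $\partial\tilde\Om$ satisfies $\partial\sigma(X)=-h\,\partial\phi(X)$. Hence
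\[
h^{-1}\LL(\sigma-h)(X)\ge(A-C)|X|^2-C|X||\partial\phi(X)|+(A-1)|\partial\phi(X)|^2,
\]
which is nonnegative for $A$ large. So $\tilde\Om$ is the domain of existence of a holomorphic function. It contains $\Om_{K,t}$ for $t=\eps^2/3$, and it omits $p+\eps^m\nu_p$ for all $p\in L$. Therefore $R(p;K,t)\le\eps^m=(3t)^{m/2}$ on $L$. Since $m$ is arbitrary, the proof is complete.
\end{proof}

\section{Gaining derivatives off the diagonal}
Let $D$ be a bounded pseudoconvex domain. We work with $L^2$ forms of type $(0,q)$, in all degrees at once. Let $\Pi$ be the orthogonal projection onto $\ker\db$. Let $P$ be the Bergman projection in degree $0$, and $P=0$ in positive degree. For $f$ of positive degree, let $Sf$ be the solution of $\db v=\Pi f$ orthogonal to $\ker\db$, and let $S=0$ in degree $0$. We put $G=S+S^*$, and $\DD=\db+\db^*$ with domain $\Dom\db\cap\Dom\db^*$. The Hodge decomposition gives
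\begin{equation}\label{hodge}
\DD G=I-P,\qquad G\DD=I-P\ \text{ on }\Dom\DD,\qquad GP=\DD P=P\DD=0.
\end{equation}
In positive degree, $\Box=\DD^2$ has the inverse $N=G^2$, which is the $\db$-Neumann operator. Moreover $S=\db^*N$, $S^*=N\db$ on $\Dom\db$, and $P=I-\db^*N\db$ on the functions in $\Dom\db$ (see \cite{St10}). We write $P_D$ and $G_D$ when the domain matters.

The following lemma is essentially due to Berndtsson and Charpentier \cite{BC00}. We include their argument in the form that we need.

\begin{Lem}\label{lBC}
Let $\psi$ be smooth near $\bar D$ with $\LL\psi(X)\ge16|\partial\psi(X)|^2$. Then $P$ and $G$ are bounded on $L^2(D,e^\psi)$, with norms depending only on the diameter of $D$.
\end{Lem}
\begin{proof}
We may assume $D\subset B(0,M)$. After adding $\alpha|z|^2$ to $\psi$, with $\alpha=(4M)^{-2}$, we have $\LL\psi(X)\ge8|\partial\psi(X)|^2$ and $\LL\psi(X)\ge\alpha|X|^2$. Write $\|\cdot\|_\pm$ for the norms of $L^2(e^{\pm\psi})$. Let $|\cdot|_*$ be the pointwise norm dual to the form $\sum'_I\sum_{jk}\psi_{z_j\bar z_k}f_{jI}\bar f_{kI}$. Then $|f|_*^2\le|f|^2/\alpha$ and $|\db\psi\wedge v|_*^2\le|v|^2/8$. H\"ormander's estimate, in the form of \cite{D82}, says that the minimal solution in $L^2(e^{-\psi})$ of $\db v=f$ satisfies $\|v\|_-^2\le\int|f|_*^2e^{-\psi}$.

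If $v\in\Dom\db$ is orthogonal to $\ker\db$ in $L^2$, then $e^\psi v$ is such a minimal solution. Hence
\begin{equation}\label{DFef}
\|v\|_+^2\le\int|\db v+\db\psi\wedge v|_*^2\,e^\psi.
\end{equation}
This gives $\|Sf\|_+\le C\|\Pi f\|_+$.

Let $Q$ be the projection onto $\ker\db$ in $L^2(e^{-\psi})$, and put $g=e^{-\psi}Q(e^\psi f)$. Then $\|g\|_+\le\|f\|_+$, $\Pi g=\Pi f$ and $\db g=-\db\psi\wedge g$. By \eqref{DFef} for $v=g-\Pi f$, we get $\|g-\Pi f\|_+^2\le\frac18\|\Pi f\|_+^2$. Hence $\|\Pi f\|_+\le2\|f\|_+$, and so $\Pi$ and $S$ are bounded on $L^2(e^\psi)$.

By duality, $\Pi$ is bounded on $L^2(e^{-\psi})$. So is $S$, because $Sf=(I-\Pi)v$ where $v$ is H\"ormander's solution of $\db v=\Pi f$. By duality again, $S^*$ is bounded on $L^2(e^\psi)$.
\end{proof}

For $D\subset\Om$ and disjoint compact sets $K,L\subset\bar\Om$, we consider the estimate
\begin{equation}\label{gain}
\int_{D\cap L}|Tf|^2\delta^{-\eta}\le C\int_D|f|^2\quad\text{for all $f$ vanishing outside $K$}.
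\end{equation}
Here $\delta$ is still the distance to $\bO$. We obtain \eqref{gain} by using a barrier as a weight. The extremal function of an interior ball is used in a similar way by Chen \cite{Che17}.

\begin{Pro}\label{pgain}
Let $W$ have barriers. There is $\eta>0$ such that \eqref{gain} holds for $T=P_D$ and $T=G_D$, whenever $L\subset\Om\cup W$. The constant $C$ is independent of the pseudoconvex domain $D\subset\Om$.
\end{Pro}
\begin{proof}
It suffices to estimate the integral near a point $p\in L\cap W$. Take a barrier $u$ at $p$, of exponent $\eta_0$, with $B(p,3\rho)\cap K=\emptyset$. Extend $u(z-8\eps\nu_p)$ by $-1$ outside $B(p,2\rho)$, and let $u_\eps$ be its convolution with $\theta_\eps$. This is smooth, negative and psh near $\bar\Om$. Lemma~\ref{lBC} applies to $\psi=-\frac1{16}\log(-u_\eps)$. We have $\psi=0$ on $K$, and $e^\psi\ge c(\delta+\eps)^{-\eta_0/16}$ in a fixed neighborhood of $p$. Now let $\eps\to0$.
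\end{proof}

We come to the self-improvement. The constants in \eqref{gain} may be arbitrarily bad when $K$ and $L$ approach each other. What matters is that $\eta$ stays fixed.

\begin{Pro}\label{pboot}
Assume that $N$ is compact on $\Om$ in all positive degrees. Let $U\subset\C^n$ be open, and assume that \eqref{gain} holds with a fixed $\eta$ for $D=\Om$, $T=P,G$, and all $K$, $L$ with $L\subset U$. Let $u$ be a form of positive degree on $\Om\cap U$, with $\zeta u,\zeta\DD u\in\Dom\DD$ for all $\zeta\in C^\infty_c(U)$. Then, for $s\ge0$,
\[
\Box u\in H^s_{\rm loc}(U\cap\bar\Om)\quad\Longrightarrow\quad u\in H^s_{\rm loc}(U\cap\bar\Om).
\]
\end{Pro}
\begin{proof}
By \cite{KN65}, compactness implies that $N$ is bounded on all the spaces $H^s=H^s(\Om)$, $s\ge0$. Hence $P$ and $G$ map $H^{k+2}$ into $H^k$ for all $k$.

We may assume $\eta<1$, and we put $\kappa=\eta/2$. Let $\chi_1\in C_c^\infty(U)$ and $\chi_2\in C^\infty(\bar\Om)$ have disjoint supports, and let $T$ be $P$ or $G$. For $f\in L^2$, the form $h=T\chi_2f$ has harmonic coefficients outside $\supp\chi_2$, by \eqref{hodge}. By \eqref{gain} and the interior gradient estimate for harmonic functions, $\delta^{1-\kappa}\nabla(\chi_1h)\in L^2$. This implies $\chi_1h\in H^\kappa$ (see \cite[\S4]{JK95}). So $\chi_1T\chi_2$ is bounded from $H^0$ to $H^\kappa$.

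We interpolate with the bound $H^{k+2}\to H^k$, at the parameter $\theta=s/(k+2)$, and get
\[
\chi_1T\chi_2:H^s\to H^{s+(1-\theta)\kappa-2\theta},\qquad T:H^s\to H^{s-2\theta}.
\]
For fixed $s$, we can make $\theta$ as small as we wish by taking $k$ large. Next, let $\chi\in C_c^\infty(U)$ be $1$ near $\supp\chi_1$ and $0$ near $\supp\chi_2$. Then
\[
\chi_1G^2\chi_2=\chi_1G\,(\chi G\chi_2)+\big(\chi_1G(1-\chi)\big)\,G\chi_2.
\]
We conclude that
\begin{equation}\label{alls}
\chi_1T\chi_2:H^s\to H^{s+\kappa/2}\quad\text{for all $s\ge0$ and }T=P,\,G,\,G^2.
\end{equation}

After subtracting $N(\zeta\Box u)\in H^s$ from $u$ and shrinking $U$, we may assume $\Box u=0$. Let $v=\DD u$. For $\zeta\in C^\infty_c(U)$, the commutator $\sigma=[\DD,\zeta]$ is multiplication by a smooth matrix supported in $\supp\nabla\zeta$. We have
\[
\DD(\zeta v)=\sigma v,\qquad\DD(\zeta u)=\zeta v+\sigma u.
\]
The second identity gives $P\zeta v=-P\sigma u$. Since $P\zeta u=0$, we obtain from \eqref{hodge}
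\[
\zeta v=G\sigma v-P\sigma u,\qquad\zeta u=G^2\sigma v+G\sigma u.
\]
Suppose that $u,v\in H^{s'}_{\rm loc}(U\cap\bar\Om)$. By \eqref{alls}, they are locally in $H^{s'+\kappa/2}$ in the interior of $\{\zeta=1\}$. As $\zeta$ is arbitrary, this holds in all of $U\cap\bar\Om$. Starting from $s'=0$, we find that $u$ is smooth.
\end{proof}

We say that the $\db$-Neumann problem on $\Om$ is hypoelliptic if, for every $L^2$ form $f$ of positive degree, $Nf$ is smooth on each open subset of $\bar\Om$ on which $f$ is smooth.

\begin{Thm}\label{tcrit}
The $\db$-Neumann problem on $\Om$ is hypoelliptic if and only if there is $\eta>0$ such that \eqref{gain} holds for $D=\Om$, $T=P,G$ and all disjoint compact sets $K$, $L$. In this case $N$ is compact, and the Bergman kernel is smooth on $\bar\Om\times\bar\Om$ outside the diagonal of the boundary.
\end{Thm}
\begin{proof}
Assume hypoellipticity, and let $\chi_1$, $\chi_2$ have disjoint supports. By the closed graph theorem, $\chi_1N\chi_2$ and its adjoint map $L^2$ continuously into $C^\infty(\bar\Om)$. Thus all derivatives of the kernel in either variable alone are in $L^2(\Om\times\Om)$, and so the kernel is smooth on $\bar\Om\times\bar\Om$. Off the diagonal, the kernels of $P$ and $G$ are derivatives of that of $N$ (cf.\ \cite{Ke72}). They are therefore smooth there, and \eqref{gain} holds for every $\eta<1$.

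For the converse, by Proposition~\ref{pboot} we only need to prove that $N$ is compact. We argue as in Kasparov's lemma on pseudolocal operators. The bound $\chi_1G\chi_2:H^0\to H^\kappa$ was obtained from \eqref{gain} alone. So $\chi_1G\chi_2$ is compact, and hence so is $\chi_1N\chi_2=\chi_1G^2\chi_2$.

Divide $\C^n$ into cubes of side $\rho$, with centers $c_j$ and characteristic functions $1_j$. Modulo compact operators, $N$ is the sum of the $1_jN1_k$ over the pairs of cubes which touch. The norm of this sum is at most $3^{2n}\max_j\|1_jN^{1/2}\|^2$. For a smooth psh function $-1\le b\le0$, the basic estimate \cite[Ch.~2]{St10} gives
\[
\int_\Om{\sum_I}'\sum_{k,l}b_{z_k\bar z_l}u_{kI}\bar u_{lI}\le e\|\DD u\|^2.
\]
We take $b=\log\big((|z-c_j|^2+\rho^2)/M^2\big)/\log(M^2/\rho^2)$ with $M$ large, and get $\|1_jN^{1/2}\|^2\le C\rho^2|\log\rho|$. Letting $\rho\to0$, we see that $N$ is a norm limit of compact operators.
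\end{proof}

\begin{Thm}\label{tN}
Let $W\subset\bO$ be open. Assume that extendibility is damped on $W$, or that $W$ has barriers. Let $1\le q\le n$, $s\ge0$ and $p\in W$. If $f\in L^2_{(0,q)}(\Om)$ is of class $H^s$ near $p$, then so is $Nf$. In particular, $Nf$ and $\db^*Nf$ are smooth on each open subset of $\Om\cup W$ on which $f$ is smooth.
\end{Thm}
\begin{proof}
By Proposition~\ref{pbar}, $W$ has barriers in either case. We pass to a small subdomain by a standard construction. Take a local defining function $r_1$ with $r_1(z+x\nu_p)=r_1(z)+x$ for real $x$. Its level sets are pseudoconvex, so $\LL r_1(X)\ge-C|X||\partial r_1(X)|$. Let $\chi(x)=e^{-1/(x-\rho^2)}$ for $x>\rho^2$, and $\chi(x)=0$ otherwise. Let $D$ be the component of
\[
\{z\in B(p,2\rho):r_1(z)+M\chi(|z-p|^2)<0\}
\]
which contains $\Om\cap B(p,\rho)$. For $\rho$ small and $M$ large and generic, $D$ is a smooth domain. It is strictly pseudoconvex outside $\bar B(p,\rho)$, because $\chi''/\chi'$ is large.

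By Lemma~\ref{lP}, $\partial D$ is a countable union of compact sets with property $(P)$. Hence it has property $(P)$ \cite{S87}, and the $\db$-Neumann operator of $D$ is compact \cite{C84}. In $U=B(p,\rho/2)$, the function $\delta$ is also the distance to $\partial D$. By Proposition~\ref{pgain}, we can therefore apply Proposition~\ref{pboot} on the domain $D$ to the form $u=Nf|_{\Om\cap U}$.
\end{proof}

\section{Passing to the Kohn Laplacian}
We assume again that $W$ has barriers, and work near $p\in W$. Adjoints are taken with respect to any smooth Hermitian metric and any smooth density on $\bO$. We use the microlocalization of Kohn \cite{K02}. As in \cite{BPZ14}, the localizing function is put into the weight of the basic estimate, but here it depends on the frequency.

Let $Z_1,\dots,Z_{n-1}$ be an orthonormal frame of $T^{1,0}\bO$, with dual frame $\omega_j$ and Levi matrix $(c_{jk})\ge0$. Let $Z_n$ be a $(1,0)$ field with $Z_nr=1$. Choose coordinates $(x,t)\in\R^{2n-2}\times\R$ on $\bO$ in which $Z_n-\bar Z_n=D_t:=-i\partial_t$, and let $\tau$ be dual to $t$. The common characteristic set of the $Z_j$, $j<n$, splits into $\Sigma^+$ and $\Sigma^-$ according to the sign of $\tau$.

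We let $\fd$ be any operator which raises the degree by one and differs from $\db_b$ by a term of order zero. For a weight $\phi$, we write $\|\cdot\|_\phi$ for the norm of $L^2(e^{-\phi})$, and set
\[
Z_j^\phi=Z_j-Z_j\phi,\qquad\iota u={\sum_I}'\sum_j(Z_j\phi)u_{jI}\,\bar\omega_I.
\]
The adjoint of $\fd$ in $L^2(e^{-\phi})$ is $\fd^*+\iota$. For a test form $u$, the usual integration by parts gives
\begin{multline*}
2\|\fd u\|_\phi^2+2\|\fd^*u+\iota u\|_\phi^2\ge\sum_j\|\bar Z_ju\|_\phi^2+\Re{\sum_I}'\sum_{j,k}([Z_j^\phi,\bar Z_k]u_{jI},u_{kI})_\phi\\
-C\|u\|_\phi\Big(\|u\|_\phi+\sum_j\|\bar Z_ju\|_\phi\Big),
\end{multline*}
with $C$ independent of $\phi$. By Cartan's formula,
\[
[Z_j^\phi,\bar Z_k]=\partial\db\phi(Z_j,\bar Z_k)+c_{jk}(D_t-Z_n\phi)+\sum_{l<n}(a_{jk}^lZ_l^\phi+b_{jk}^l\bar Z_l),
\]
where $a^l_{jk}$ and $b^l_{jk}$ do not depend on $\phi$. After an integration by parts, the last sum joins the error term. With $v=e^{-\phi/2}u$ and $X_I=\sum_ju_{jI}Z_j$, we obtain
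\begin{multline}\label{basic}
{\sum_I}'\int\LL\phi(X_I)e^{-\phi}+\Re{\sum_I}'\sum_{j,k}\big(c_{jk}(D_t-\Re Z_n\phi)v_{jI},v_{kI}\big)\\
\le C\big(\|\fd u\|_\phi^2+\|\fd^*u\|_\phi^2+\|\iota u\|_\phi^2+\|u\|_\phi^2\big).
\end{multline}

\begin{Pro}\label{pmicro}
Let $u$ be a distribution form of positive degree near $p$, with $\WF(u)\subset\Sigma^+$. If $\fd u$ and $\fd\fd^*u$ are smooth near $p$, then so is $u$.
\end{Pro}
\begin{proof}
We cut off $u$ and put $w=\fd^*u$. Then $u$ and $w$ have compact support in the coordinate patch, and $\fd u$ and $\fd w$ are smooth outside a compact set $L\not\ni p$. Fix a cut-off $\zeta$ equal to $1$ near $\supp u$. Let $\Delta_j$ be the Littlewood--Paley multipliers on $\R^{2n-1}$, supported in $2^{j-1}\le|\xi|\le2^{j+1}$, and set $u_j=\zeta\Delta_ju$ and $w_j=\zeta\Delta_jw$.

We take $\eps=2^{-k}$ and consider only the indices $2k\le j\le4k$. For a fixed $\ell_0$ and large $k$, the $L^2$ norms of $\Delta_j$ applied to $u$, $w$, $\fd u$ and $\fd w$ are at most $\eps^{-\ell_0}$. Let $\ell\ge1$ be arbitrary. Take $\phi$ from Proposition~\ref{pweight}, with $E=\supp\zeta$, $p\notin\bar U$, $m=2(\ell+\ell_0+1)$, and $A$ to be chosen. Below, $C$ is independent of $A$, $\ell$ and $k$, once $k$ is large in terms of $A$ and $\ell$. ``Negligible'' means $O(\eps^\infty)$ in every Sobolev norm. We need three facts.

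(a) \emph{For $f=\fd u$ and $f=\fd w$ we have $\|\zeta\Delta_jf\|_\phi\le\eps^\ell$.} Indeed, $\Delta_jf$ is negligible outside $V$, and $e^{-\phi}\le\eps^m$ on $V$.

(b) \emph{For $Y=\fd$ and $Y=\fd^*$ we have}
\[
\|Yu_j-\zeta\Delta_jYu\|_\phi\le C\max_{|i-j|\le2}\|u_i\|_\phi+O(\eps^\infty),
\]
\emph{and likewise for $w$.} Up to a negligible term, the form on the left is $\zeta[Y,\Delta_j]\sum_{|i-j|\le2}u_i$. The kernel of $[Y,\Delta_j]$ is bounded by $C_M2^{(2n-1)j}(1+2^j|y-y'|)^{-M}$ for every $M$. Its part in $|y-y'|>\eps^{3/2}$ contributes $O(\eps^\infty)$, because $2^j\ge\eps^{-2}$. On the remaining part $|\phi(y)-\phi(y')|\le1$, and Schur's test applies.

(c) \emph{For $A$ large,}
\[
\|u_j\|_\phi+\|\iota u_j\|_\phi\le CA^{-1/2}\big(\|\fd u_j\|_\phi+\|\fd^*u_j\|_\phi\big)+O(\eps^\infty).
\]
To see this, note that $\hat u$ decreases rapidly outside a cone $\tau\ge c|\xi|$, and that the derivatives of order $M$ of $\zeta e^{-\phi/2}$ are $O(\eps^{-M})$. Hence, up to a negligible term, $v=e^{-\phi/2}u_j$ has its spectrum in $\tau\ge\mu:=\eps^{-3/2}$. Since $|Z_n\phi|\le\mu$ and $(c_{jk})\ge0$, the second term of \eqref{basic} does not increase when $\Re Z_n\phi$ is replaced by $\mu$. We apply the sharp G\aa rding inequality for systems \cite{LN66} in the variable $t$ to $e^{-i\mu t}v$. It shows that this term is at least $-C\|u_j\|_\phi^2-O(\eps^\infty)$. The first term of \eqref{basic} is at least $cA(\|u_j\|^2_\phi+\|\iota u_j\|_\phi^2)$, by Proposition~\ref{pweight}\,(i). This proves (c).

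Now set
\[
e_j=\|u_j\|_\phi+\|w_j\|_\phi,\qquad E_j=\eps^\ell+\max_{|i-j|\le4}e_i,
\]
and let $2k+4\le j\le4k-4$. For $|i-j|\le2$, (a) and (b) bound the norms of $\fd u_i$, $\fd^*u_i$ and $\fd w_i$ by $CE_j$. Then (c) gives
\[
\|u_i\|_\phi+\|\iota u_i\|_\phi\le CA^{-1/2}E_j,
\]
and (b) gives in turn $\|w_j-\fd^*u_j\|_\phi\le CA^{-1/2}E_j$. Since
\[
(w_j,\fd^*u_j)_\phi=(\fd w_j,u_j)_\phi-(w_j,\iota u_j)_\phi,
\]
we find $\|w_j\|_\phi^2\le CA^{-1/2}E_j^2$. Altogether, $e_j\le CA^{-1/4}E_j$.

Choose $A$ so that $CA^{-1/4}\le2^{-8\ell}$. For $|j-3k|\le1$ we can iterate the last inequality at least $k/8$ times, and we get $e_j\le C\eps^{\ell-\ell_0}$. Now $\phi\le1$ outside $U$, and $\ell$ is arbitrary. Thus $\Delta_ju$ decreases faster than any power of $2^{-j}$ in $L^2$ of a fixed neighborhood of $p$. Its derivatives grow at most like powers of $2^j$. By interpolation, $u=\sum\Delta_ju$ is smooth near $p$.
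\end{proof}

\begin{Thm}\label{tb}
Let $W\subset\bO$ be open. Assume that extendibility is damped on $W$, or that $W$ has barriers. The following hold for distributions near any point of $W$.
\begin{itemize}
\item[(i)] If $u$ is a $(0,q)$ form, $1\le q\le n-2$, and $\Box_bu$ is smooth, then $u$ is smooth.
\item[(ii)] If $u=\db_b^*v$ for a $\db_b$-closed $(0,1)$ form $v$, and $\db_bu$ is smooth, then $u$ is smooth. For $n=2$, this is the hypoellipticity of $\db_b$ modulo its null space.
\end{itemize}
\end{Thm}
\begin{proof}
Let $u$ have degree $q$, with $\Box_bu$ smooth. Since $\Box_b$ is elliptic outside $\Sigma^+\cup\Sigma^-$, we can write $u=u^++u^-$ with $\WF(u^\pm)\subset\Sigma^\pm$. The forms $\Box_bu^\pm$ have disjoint wave front sets and a smooth sum, so they are smooth.

Let $q\ge1$ and $\fd=\db_b$. The form $h=\fd u^+$ satisfies $\fd h=0$ and $\fd\fd^*h=\fd\Box_bu^+$, so it is smooth by Proposition~\ref{pmicro}. Then $\fd\fd^*u^+=\Box_bu^+-\fd^*h$ is smooth, and the same proposition shows that $u^+$ is smooth.

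Let $q\le n-2$. The conjugate linear Hodge operator $\star$ sends degree $q$ to degree $n-1-q\ge1$ and exchanges $\Sigma^-$ with $\Sigma^+$. With suitable signs depending on the degree, $\fd=\pm\star\db_b^*\star^{-1}$ has the principal part of $\db_b$. It satisfies $\fd^2=0$ and $\fd\fd^*+\fd^*\fd=\star\,\Box_b\star^{-1}$. The previous argument, applied to $\star u^-$, shows that $u^-$ is smooth. This proves (i).

In (ii), $\Box_bv=\db_bu$ is smooth, so $\WF(u)\subset\WF(v)\subset\Sigma^-$. Also $\Box_bu=\db_b^*\db_bu$ is smooth and $u$ has degree $0$, so $\WF(u)\subset\Sigma^+$.
\end{proof}

\section{Squeezing domains along curves}
We now go back from estimates to barriers. Until the final theorem we make the following assumption.
\begin{itemize}
\item[(H)] There is $\eta>0$ such that, for all disjoint compact sets $K$, $L$, the estimate \eqref{gain} holds for $T=P_D$, with $C$ independent of the pseudoconvex domain $D\subset\Om$.
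\end{itemize}
Since $P_D$ acts separately on the components, (H) extends to pseudoconvex open sets.

By a \emph{curve} we mean a set $\Gamma=\{g=0\}$, where $g$ is a holomorphic map from a pseudoconvex subdomain of $\Om$ to $\C^{n-1}$ having $0$ as a regular value. For an open set $Y\Subset\Gamma$, let $P_Y$ be the orthogonal projection of the $L^2$ forms of type $(1,0)$ onto the holomorphic ones. Functions on $Y$ are measured by Euclidean area. On $\Gamma$, the function $|z|^2$ has Laplacian $4$ and bounded gradient. An integration by parts thus gives
\begin{equation}\label{poinc}
\|v\|\le C\|dv\|=C\sqrt2\,\|\partial v\|,\qquad v\in H^1_0(Y),
\end{equation}
with $C$ independent of $Y$ and $\Gamma$. By this and Weyl's lemma, $\ker P_Y=\partial H_0^1(Y)$.

\begin{Lem}\label{lsq}
Let $K,L\subset\C^n$ be disjoint compact sets, and let $Y\Subset\Gamma\cap\Lambda_\eps$. If $\alpha$ vanishes outside $K$, then $\|P_Y\alpha\|_{L^2(Y\cap L)}\le C\eps^{\eta/2}\|\alpha\|$. The constant is independent of $Y$, $\Gamma$ and $\eps$.
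\end{Lem}
\begin{proof}
Let $\pi$ be a holomorphic retraction of a neighborhood of $\Gamma$ onto $\Gamma$ \cite{DG60}. Then $\Phi=(\pi,g)$ is biholomorphic from a neighborhood of $\bar Y$ onto a neighborhood of $\bar Y\times\{0\}$ in $\Gamma\times\C^{n-1}$. For small $s$, the set $D=\Phi^{-1}(Y\times B(0,s))$ is Stein, hence pseudoconvex, and it lies in $\Om\cap\Lambda_\eps$.

The Bergman projection on $(n,0)$ forms is invariant under biholomorphisms. On the product, it sends $\alpha\wedge dg_1\wedge\dots\wedge dg_{n-1}$ to $P_Y\alpha\wedge dg_1\wedge\dots\wedge dg_{n-1}$. We apply (H) to fixed disjoint closed neighborhoods of $K$ and $L$, and take $s$ small.
\end{proof}

\begin{Lem}\label{lharm}
Let $B_0\Subset B$ be concentric balls, and let $Y\Subset\Gamma\cap\Lambda_\eps$ be contained in $B$. Let $h\in H^1(Y)$ be real and harmonic, with $\zeta h\in H_0^1(Y)$ for all $\zeta\in C_c^\infty(B)$. Then, for every $m$,
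\[
\|h\|_{H^1(Y\cap B_0)}\le C_m\eps^m\|h\|_{H^1(Y)},
\]
where $C_m$ is independent of $h$, $Y$, $\Gamma$ and $\eps$.
\end{Lem}
\begin{proof}
It suffices to obtain the factor $\eps^{\eta/2}$, because we can then iterate through intermediate balls. Take $B_0\Subset B_1\Subset B$ and $Y_i=Y\cap B_i$. Let $\zeta\in C_c^\infty(B)$ be $1$ near $\bar B_1$. The form $\partial h$ is holomorphic and $P_Y\partial(\zeta h)=0$, so $\partial h=P_Y\partial((1-\zeta)h)$. By Lemma~\ref{lsq},
\begin{equation}\label{dh}
\|dh\|_{L^2(Y_1)}\le C\eps^{\eta/2}\|h\|_{H^1(Y)}.
\end{equation}
To estimate $h$ itself, we work on $Y_1$. Let now $\zeta\in C_c^\infty(B_1)$ be $1$ near $\bar B_0$, and write
\[
h\,dz_k=\partial(\zeta z_kh)-\zeta z_k\partial h+\big((1-\zeta)h\,dz_k-z_kh\,\partial\zeta\big).
\]
The first term is killed by $P_{Y_1}$, the second is controlled by \eqref{dh}, and the third vanishes near $\bar B_0$. Thus the norm of $P_{Y_1}(h\,dz_k)$ on $Y_0$ is at most $C\eps^{\eta/2}\|h\|_{H^1(Y)}$.

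On the other hand, $(I-P_{Y_1})(h\,dz_k)=\partial v$ with $v\in H_0^1(Y_1)$. By Stokes' formula and \eqref{poinc},
\[
\|\partial v\|^2=(h\,dz_k,\partial v)\le C\|v\|\,\|dh\|_{L^2(Y_1)}\le C\|\partial v\|\,\|dh\|_{L^2(Y_1)}.
\]
So this part is also controlled by \eqref{dh}. We sum over $k$, noting that $\sum_k|dz_k|^2$ is a positive absolute constant on $\Gamma$.
\end{proof}

We apply this lemma to curves on which, on average, a solution of the Monge--Amp\`ere equation is almost harmonic.

\begin{Pro}\label{pconv}
If {\rm(H)} holds, then $\bO$ has barriers.
\end{Pro}
\begin{proof}
Fix $p\in\bO$ and $\rho$, and put $B=B(p,2\rho)$. Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $B$ and $\chi=1$ outside $B(p,3\rho)$. With $r$ and $\lambda$ as in \eqref{DF}, the domain $\Om'=\{r<-\eps^3\}$ is strictly pseudoconvex for small $\eps$. Let $\omega=dd^c|z|^2$ and $\tau=\eps^{4n+2}$. By \cite{CKNS85} there is a strictly psh function $u\in C^\infty(\bar\Om')$ with
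\[
(dd^cu)^n=\tau^n\omega^n\ \text{ in }\Om',\qquad u=-\chi\ \text{ on }\partial\Om'.
\]
We have
\begin{equation}\label{ubounds}
-2\le u\le0,\qquad-\chi+C\eps^{-3a}(\lambda+\eps^{3a})\le u\le-\chi+C\delta.
\end{equation}
The lower bounds follow from the comparison principle; for the first, compare with $-1+\tau(|z|^2-M^2)$. The upper bounds follow by comparison with the harmonic extension of $-\chi$, which is Lipschitz uniformly in $\eps$.

Put
\[
w=-u+C_0\eps^{-a}\lambda,\qquad E=\{z\in\Om'\cap B:w(z)>0\},
\]
where $C_0\ge1$ is so large that $E\subset\Lambda_{\eps/2}$. On $B$, \eqref{ubounds} gives $w\le C\eps^{-3}\dist(\cdot,\partial\Om')-\eps^{2a}$. So $E$ is at distance at least $2c\eps^5$ from $\partial\Om'$, for some $c>0$. Let $0\le\beta\le1$ be continuous, equal to $1$ on $E$, and supported in $\Om'$ at distance at least $c\eps^5$ from $\partial\Om'$. Let $0\le\beta_0\le1$ be continuous, equal to $1$ on $B(p,\rho)$, and supported in $B_0=B(p,3\rho/2)$. Fix a pseudoconvex domain $\Om''$ with $\supp\beta\subset\Om''\Subset\Om'$.

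\emph{Step 1: an estimate on each curve.} Let $\Gamma$ be a curve defined in $\Om''$, and $Y=\Gamma\cap E$. By the Dirichlet principle, $w=h+v$ on $Y$, with $h$ harmonic, $v\in H_0^1(Y)$, $0\le h\le2$ and $\|dh\|\le\|dw\|$. Since $w$ vanishes on $\partial Y\cap B$, Lemma~\ref{lharm} applies to $h$. On $Y$ we have $-\Delta w\le\Delta u$ and $v^+\le2$, where $v^+=\max(v,0)$. Hence
\[
\|dv^+\|^2=-\int_Yv^+\Delta w\le2\int_Y\Delta u.
\]
From $w\le h+v^+$ and \eqref{poinc} we obtain, for every $m$,
\begin{equation}\label{curve}
\int_\Gamma\beta_0(w^+)^2\omega\le C_m\eps^m\int_\Gamma\beta\,(\omega+dw\wedge d^cw)+C\int_\Gamma\beta\,dd^cu.
\end{equation}

\emph{Step 2: averaging.} By Bremermann's theorem \cite[Th\'eor\`eme 9]{S75}, $u$ is a uniform limit on $\bar\Om''$ of functions $\max_jc_j\log|f_j|$, with $c_j>0$ and $f_j$ holomorphic. Taking the $c_j$ rational and passing to powers, we see that $u$ is also a uniform limit of functions $\frac1k\log|F|$, where $F$ is a holomorphic vector without zeros.

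By Sard's theorem, almost every choice of $n-1$ linear combinations of the components of $F$ defines a curve in $\Om''$. By Crofton's formula, the mean of the currents of integration on these curves is a positive multiple of $(dd^c\log|F|)^{n-1}$. The forms in \eqref{curve} are continuous, with compact support in $\Om''$. We average \eqref{curve} and pass to the limit, using the continuity of Monge--Amp\`ere products under uniform convergence \cite{BT76}. With $\Theta=(dd^cu)^{n-1}$, the result is
\[
\int\beta_0(w^+)^2\omega\wedge\Theta\le C_m\eps^m\int\beta\,(\omega+dw\wedge d^cw)\wedge\Theta+C\tau^n.
\]
We have $dw\wedge d^cw\le dd^c(u+2)^2+C\eps^{-8}\omega$. The Chern--Levine--Nirenberg inequality, on balls of radius comparable to $\eps^5$, then bounds the integral on the right by $C\eps^{-M}$, where $M$ depends only on $n$. On the left, $\omega\wedge\Theta\ge\tau^{n-1}\omega^n$, by the inequality between arithmetic and geometric means. We choose $m=M+n(4n+2)$ and conclude that
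\begin{equation}\label{small}
\int_{\Om'\cap B(p,\rho)}(w^+)^2\,dV\le C\tau=C\eps^{4n+2}.
\end{equation}

\emph{Step 3: the barrier.} Let $z_o\in\Om$ be near $p$, and choose $\eps^2=\delta(z_o)$. For $z\in\Om\cap B(p,5\rho)$, let $\tilde u(z)$ be the mean of $u$ over the ball $B(z-4\eps^2\nu_p,\eps^2)$, which lies in $\Om'$. This is a nonpositive psh function. On the ball corresponding to $z_o$ we have $-u\le w^++C\eps^a$. So \eqref{small} gives $-\tilde u(z_o)\le C\eps+C\eps^a$.

For $|z-p|\ge4\rho$, \eqref{ubounds} gives $\tilde u\le-1+C(\delta+\eps^2)$. Thus $\tilde u+C_1\lambda\le-\frac12$ there, for a suitable $C_1$. Therefore $\max(-1,2\tilde u+2C_1\lambda)$ extends by $-1$ to a psh function on $\Om$. Its value at $z_o$ is at least $-C\delta(z_o)^{a/2}$.
\end{proof}

\begin{Thm}\label{tequiv}
For a smooth bounded pseudoconvex domain $\Om\subset\C^n$, $n\ge2$, the following are equivalent.
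\begin{itemize}
\item[(i)] Extendibility is damped on $\bO$.
\item[(ii)] $\sup_{p\in L}R(p;K,t)=O(t^m)$ for all $m$ and all disjoint compact sets $K,L\subset\bO$.
\item[(iii)] $\bO$ has barriers.
\item[(iv)] There is $\eta>0$ such that, for every $\rho>0$, all analytic discs $\mathcal A:\bar\Delta\to\Om$ satisfy
\[
\big|\{\theta:|\mathcal A(e^{i\theta})-\mathcal A(0)|>\rho\}\big|\le C_\rho\,\delta(\mathcal A(0))^\eta.
\]
\item[(v)] There is $\eta>0$ such that, for all disjoint compact sets $K$, $L$, the estimate \eqref{gain} holds for $P_D$ and $G_D$, uniformly over the pseudoconvex domains $D\subset\Om$.
\item[(vi)] The same holds for the Bergman projections $P_D$ alone.
\end{itemize}
Under these conditions the $\db$-Neumann problem is hypoelliptic, the Bergman kernel is smooth outside the diagonal of the boundary, and the conclusions of Theorem~\ref{tb} hold on all of $\bO$.

If one of these conclusions fails, then for every $\gamma>1$ there are disjoint compact sets $K,L\subset\bO$, numbers $t_j\to0$ and points $p_j\in L$ such that every holomorphic function in $\Om_{K,t_j}$ extends to $B(p_j,t_j^\gamma)$. In particular, every holomorphic function in $\Om$ which extends across $K$ also extends across some point of $L$.
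\end{Thm}
\begin{proof}
Propositions~\ref{pbar} and~\ref{pbump} give (i)$\Rightarrow$(iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is obvious. Propositions~\ref{pgain} and~\ref{pconv} give (iii)$\Rightarrow$(v)$\Rightarrow$(vi)$\Rightarrow$(iii).

Assume (iii). Cover $\bO$ by finitely many neighborhoods $V_i\subset B(p_i,\rho/2)$ on which barriers $u_i$ of radius $\rho/2$ satisfy $-u_i\le C\delta^\eta$. If $\mathcal A(0)\in V_i$, the submean inequality bounds the measure in (iv) by $-2\pi u_i(\mathcal A(0))$. Otherwise $\delta(\mathcal A(0))$ is bounded from below. So (iv) holds.

Assume (iv). By Poletsky's theorem \cite{P91}, the function
\[
u(z)=-\frac1{2\pi}\sup_{\mathcal A(0)=z}\big|\{\theta:|\mathcal A(e^{i\theta})-p|>\rho/2\}\big|
\]
is psh on $\Om$. It equals $-1$ outside $B(p,\rho)$, and $-u\le C\delta^\eta$ on $B(p,\rho/4)$. So (iii) holds.

The regularity statements follow from Theorems~\ref{tcrit}, \ref{tN} and~\ref{tb}. The last assertion is what the failure of (i) means.
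\end{proof}

\end{document}
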